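\documentclass[12pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf On the approach to jamming in random sequential adsorption of cubes and other convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider random sequential adsorption of parallel unit cubes in $\R^d$, $d\ge2$, and let $\rho(t)$ be the density at time $t$. Swendsen conjectured in 1981 that $\rho(\infty)-\rho(t)$ is asymptotic to a positive multiple of $(\log t)^{d-1}/t$. We prove this in every dimension. For randomly rotated copies of an arbitrary convex body with $f$ degrees of freedom, we show that $\rho(\infty)-\rho(t)$ is at most $t^{-1/f}$ times a power of $\log t$. The exponent $1/f=1/3$ is attained by non-circular ellipses and by rectangles, as predicted in the physics literature, but not by every non-circular planar convex body.
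\end{abstract}

\section{Introduction and statement of results}

In random sequential adsorption (RSA), particles are offered one at a time at random positions, and a particle is kept for ever if it meets none of those kept before. This is a basic model for the irreversible deposition of colloids and proteins \cite{Evans,TTVV}. The packing is jammed once the exclusion zones of the accepted particles cover space. Conjectures on how quickly this happens go back to Feder, Pomeau and Swendsen \cite{Feder,Pomeau,Swendsen}, and the predicted answer depends on the shape of the particles. We prove the prediction for parallel cubes, and find the exponent for randomly rotated ellipses and rectangles.

Let centres arrive according to a Poisson process of unit intensity in $\R^d\times(0,\infty)$, the last coordinate being time. In the \emph{cube model}, the particle offered at $x$ is $x+[-\frac12,\frac12]^d$; this is the parking problem of R\'enyi \cite{Renyi} and Pal\'asti \cite{Palasti}. In the \emph{rotated model} it is $x+gK$, where $K$ is a fixed convex body and the rotations $g\in SO(d)$ are independent and uniform. Let $\rho(t)$ be the mean number of particles per unit volume accepted by time $t$, and set
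\[
\Delta(t):=\rho(\infty)-\rho(t).
\]
On the line the model is exactly solvable; see \cite{Renyi,TTVV}.

\begin{theorem}[R\'enyi]
In the cube model with $d=1$, we have $t\Delta(t)\to e^{-2\gamma_E}$ as $t\to\infty$, where $\gamma_E$ is Euler's constant.
\end{theorem}

For $d\ge2$, Swendsen \cite{Swendsen} argued as follows. Suppose that from some time on, the space available to a new centre consists of isolated small boxes, whose sides $h_1,\dots,h_d$ have a joint density that is positive and finite at zero. Then $\Delta(t)$ should behave like a multiple of
\begin{equation}\label{e:int}
\int_{(0,1)^d}e^{-th_1\cdots h_d}\,dh=\int_0^1e^{-tv}\frac{(\log (1/v))^{d-1}}{(d-1)!}\,dv\sim\frac{\psi(t)}{(d-1)!},\qquad \psi(t):=\frac{(\log t)^{d-1}}{t}.
\end{equation}
Further heuristic and numerical support is given in \cite{BZV,PWN}. Our main result confirms the conjecture.

\begin{theorem}\label{t:main}
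In the cube model with $d\ge2$, there is a constant $c_d\in(0,\infty)$ such that
\[
\Delta(t)\sim c_d\,\frac{(\log t)^{d-1}}{t}\qquad\text{as }t\to\infty.
\]
\end{theorem}

In the rotated model, let $f$ be the number of \emph{degrees of freedom} of $K$, namely $d(d+1)/2$ minus the dimension of its symmetry group. Decay like $t^{-1/3}$ was predicted for ellipses by Talbot, Tarjus and Schaaf \cite{TTS}, and for squares and rectangles in \cite{VT,VTRT}. The general conjecture is that the exponent is $1/f$. Baule \cite{Baule} found that this rule can fail when the centres are confined to a line.

\begin{theorem}\label{t:rot}
Consider the rotated model with $d\ge2$.

(i) For every convex body $K$ there is $C<\infty$ such that $\Delta(t)=O(t^{-1/f}(\log t)^C)$ as $t\to\infty$.

(ii) If $K\subset\R^2$ is a rectangle or a non-circular ellipse, then $\liminf_{t\to\infty} t^{1/3}\Delta(t)>0$. Hence $\log\Delta(t)/\log t\to-1/3$.

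(iii) There is a convex body $K\subset\R^2$ with $f=3$ for which $\Delta(t)=O(t^{-1/2}(\log t)^C)$ for some $C<\infty$.
\end{theorem}

The closest rigorous work for $d\geq2$ concerns large volumes rather than large times. Penrose \cite{Pen} proved that the jamming limit exists. Penrose and Yukich \cite{PYuk} proved limit theorems at fixed time. Schreiber, Penrose and Yukich \cite{SPY} proved exponential stabilization and a central limit theorem at jamming. We know of no earlier proof of the rates in Theorems \ref{t:main} and \ref{t:rot}(ii), or even of their exponents.

Here is an outline of the proof. It takes the idea of counting features of the vacant set from the work of Penrose and Yang \cite{PY} on the Hall--Janson coverage theorem. They detect each vacant region through a feature determined by boundedly many grains, its lowest point, and count these features. They then show that two nearby features force a centre into a thin slab, which gains a factor that a direct estimate misses. Our features are vacant boxes determined by at most $2d$ cubes. A direct count of these loses powers of $\log t$, and the loss is removed by showing that two narrow gaps in the same direction force a centre into a thin slab (Lemma \ref{l:two}).

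The new difficulty is that the accepted centres are not Poisson. A cube that lands in a narrow gap has a nearly determined coordinate, and may create further narrow gaps, so Swendsen's assumption of a bounded density is the heart of the matter. We run the process for all side lengths on the same input and average over them, which by scaling only averages over time. After a reduction to a bounded window, we dominate the law of the packing by a finite sum of products of one-dimensional measures. This gives the upper bound. The existence of the limit then follows from a theorem on volumes of semialgebraic sets. The chain estimate and the use of a jammed shell in Section \ref{s:red} follow ideas in \cite{Pen,PYuk,SPY}.

Some questions remain. The proof gives neither a formula for $c_d$ nor a rate of convergence. In Theorem \ref{t:rot}(ii) the upper and lower bounds differ by a power of $\log t$. It would also be of interest to decide which bodies attain the exponent $1/f$, starting with rotated cubes in $\R^3$.

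Throughout, $d\ge2$, and $c,C$ denote positive finite constants that depend only on the model and may change from line to line. We write $\lambda_d$ for Lebesgue measure, $x^i$ for the $i$th coordinate of $x$, and $B(x,r)$ for the closed Euclidean ball. We set $Q:=[0,1)^d$ and $W_r:=(-r,r)^d$.

\section{Reduction to a bounded window}\label{s:red}

We treat the two models together and introduce a size parameter $\sigma\in\Sigma$. A particle is a point of $\R^d\times M$, where $M$ is the space of orientations. We say that it lies \emph{in} a subset of $\R^d$ if its centre does.

In the cube model $M$ is a single point and $\Sigma:=[1,2]^d$. Particles $x,y$ \emph{conflict} if $|x^i-y^i|\le\sigma_i$ for all $i$. Set $\pi(\sigma):=\sigma_1\cdots\sigma_d$.

In the rotated model, take as origin an interior point of $K$ fixed by its symmetries, and choose units so that $K\subset B(0,1/2)$. Neither choice affects Theorem \ref{t:rot}. Let $M$ be $SO(d)$ modulo the stabilizer of $K$, with an invariant Riemannian metric and its invariant probability measure. Then $\R^d\times M$ has dimension $f$. Particles $(x,g)$ and $(x',g')$ conflict if $x+\sigma gK$ meets $x'+\sigma g'K$. Here $\Sigma$ is a compact subset of $[1,2]$ of positive measure, to be chosen in Lemma \ref{l:slow}, and $\pi(\sigma):=\sigma^d$.

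In both models, conflicting centres are within $\ell^\infty$-distance $2$. A conflict-free family in a given bounded set has bounded size, uniformly in $\sigma$.

Let $\xi_t$ be the set of particles offered by time $t$, and let $\mathcal F_t$ be the $\sigma$-field generated by these particles and their arrival times. A \emph{chain} is a sequence of offered particles with decreasing arrival times, in which consecutive centres are within $\ell^\infty$-distance $2$. By the Mecke formula \cite[Theorem 4.4]{LP}, the mean number of $k$-step chains in $\xi_t$ starting in $W_r$ is
\begin{equation}\label{e:chain}
(2r)^d\,t\,(4^dt)^k/(k+1)!.
\end{equation}
So almost surely only finitely many particles can be reached by chains from any given one. The set $X_t(\sigma)$ of particles accepted by time $t$ is therefore defined by recursion, for all $\sigma$ at once.

Let $V(X,\sigma)$ be the set of particles that conflict with no member of $X$. The \emph{vacant set} $V_t(\sigma):=V(X_t(\sigma),\sigma)$ is open and decreases with $t$. Every offered particle conflicts with an accepted one, possibly itself, so
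\begin{equation}\label{e:empty}
V_t(\sigma)\cap\xi_t=\varnothing .
\end{equation}
Let $N_t(\sigma)$ be the number of particles in $Q$ accepted after time $t$. Dividing lengths by $\sigma$ (coordinatewise for cubes) and multiplying time by $\pi(\sigma)$ preserves the law of the input. Thus
\begin{equation}\label{e:scale}
\E N_t(\sigma)=\Delta(\pi(\sigma)t)/\pi(\sigma).
\end{equation}

The features that we shall count are the following boxes.

\begin{lemma}\label{l:box}
In the cube model, let $X$ be finite, let $U$ be a bounded open box, and let $y\in V(X,\sigma)\cap U$. Then there is an open box $B$ with $y\in B\subset V(X,\sigma)\cap U$ such that, for each $i$, the lower endpoint of the $i$th side of $B$ is either that of $U$ or $x^i+\sigma_i$ for some $x\in X$, and the upper endpoint is either that of $U$ or $x^i-\sigma_i$ for some $x\in X$.
\end{lemma}

\begin{proof}
Start with a small box around $y$ and push its $2d$ faces outwards, one after another, as far as possible. Each face stops at a face of $U$ or at an opposing face of one of the boxes $x+\prod_i[-\sigma_i,\sigma_i]$, $x\in X$.
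\end{proof}

Next we show that late vacancy forces an unlikely local event for the input. Let $\mathcal T:=\{2,4,8,\dots\}$.

\begin{lemma}\label{l:slow}
There exist $\alpha>0$, a choice of $\Sigma$ in the rotated model, and events $A(v,T,\sigma)$ for $v\in\Z^d$, $T\in\mathcal T$, $\sigma\in\Sigma$, with these properties.

(i) The event $A(v,T,\sigma)$ depends only on the input in $v+[-3,4]^d$ up to time $T$, and has probability at most $CT^{-\alpha}$.

(ii) It occurs whenever $V_T(\sigma')$ has a particle in $v+Q$ for some $\sigma'\in\Sigma$ with $\|\sigma'-\sigma\|_\infty\le1/T$.
\end{lemma}

\begin{proof}[Proof for the cube model]
By translation we may take $v=0$. At most $k_0:=7^d$ particles are ever accepted in $[-3,4]^d$. Set $\gamma:=1/(8d)$, $s_j:=T^{\gamma^j}$ and $\eta_j:=s_j^{-1/(2d)}$. Let $A(0,T,\sigma)$ be the event that for some $j\in\{0,\dots,k_0\}$, one of the following holds:
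\begin{itemize}
\item[(a)] some open cube of side $\eta_j$ in $[-3,4]^d$ misses $\xi_{s_j}$;
\item[(b)] $|x^i-y^i-2\sigma_i|\le3\eta_j$ for some $i$ and some distinct $x,y\in\xi_{s_{j+1}}\cap[-3,4]^d$.
\end{itemize}
Using a grid of mesh $\eta_j/3$, we see that (a) has probability at most $C\eta_j^{-d}\exp(-3^{-d}s_j^{1/2})$. By the Mecke formula, (b) has probability at most $Cs_{j+1}^2\eta_j=Cs_j^{-1/(4d)}$. This gives (i) with $\alpha=\gamma^{k_0}/(4d)$.

For (ii), let $y\in V_T(\sigma')\cap Q$. Choose $j\le k_0$ such that, with parameter $\sigma'$, nothing is accepted in $[-3,4]^d$ during $(s_{j+1},s_j]$. Apply Lemma \ref{l:box} with $U=y+(-1,1)^d$ and $X=X_{s_j}(\sigma')\cap[-3,4]^d\subset\xi_{s_{j+1}}$. The resulting box lies in $V_{s_j}(\sigma')$. If (a) fails, then by \eqref{e:empty} it has a side shorter than $\eta_j$. A side sharing an endpoint with $U$ is longer than $1$, so both endpoints of the short side come from $X$. Since $1/T\le\eta_j$, (b) holds.
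\end{proof}

The proof for the rotated model is in Section \ref{s:rot}. Now fix
\[
\beta:=4d(d+1),\qquad l_0:=\lceil(\beta+2+d)/\alpha\rceil,\qquad L:=20l_0+5,
\]
and let $m$ bound the size of a conflict-free family in $W_L$, for all $\sigma\in\Sigma$.

Let $X$ be a finite family in $W_L$ and let $r\in\{20,40,\dots,20l_0\}$. Write $S(X,r)$ for the set of $\sigma\in\Sigma$ such that $X$ is conflict-free and $V(X,\sigma)$ has no particle in the \emph{shell} $\{r\le\|x\|_\infty\le r+2\}$. For such $\sigma$, the \emph{window process} is RSA started from $X$, with input only in $W_r$. It has at most $m$ particles in all. Let $u_{X,r,\sigma}(t)$ be the mean number of particles that it accepts in $Q$ after time $t$.

Call a list of reals $(y_j)$ \emph{$\zeta$-generic} if $|\sum_jk_jy_j|\ge\zeta$ for every integer vector $(k_j)$ with between one and four non-zero entries, each of modulus at most $4$. Call a finite subset of $\R^d$ $\zeta$-generic if each of its $d$ lists of coordinates is.

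\begin{proposition}\label{p:red}
There exist a random $T\in\mathcal T$ with $\E[T^{\beta+1}]<\infty$, and a random partition of $\Sigma$ into at most $LT^\beta$ sets $S$, each with an associated pair $(X,r)$ such that $S\subset S(X,r)$, for which the following holds. For Borel $J\subset\Sigma$ and $t>0$,
\begin{equation}\label{e:H}
\int_J\frac{\Delta(\pi(\sigma)t)}{\pi(\sigma)}\,d\sigma=\E H_J(t),
\end{equation}
where $0\le H_J(t)\le m$ and
\begin{equation}\label{e:H2}
H_J(t)=\sum_S\int_{S\cap J}u_{X,r,\sigma}(t-T)\,d\sigma\qquad\text{if }t>T.
\end{equation}
In the cube model each $S$ is semialgebraic and each $X$ is $T^{-\beta-6}$-generic.
\end{proposition}

\begin{proof}
For $s\in\mathcal T$, fix a $(1/s)$-net $\Sigma_s\subset\Sigma$ with at most $(s+1)^d$ elements. Let $G_s\in\mathcal F_s$ be the event that $s^2>2L$ and:
\begin{itemize}
\item[1)] no chain in $\xi_s$ starting in $W_L$ leaves $W_{s^2}$, and $\xi_s$ has at most $s^{2d+2}$ particles in $W_{s^2}$;
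\item[2)] for each $\sigma\in\Sigma_s$, one of the $l_0$ shells meets no cube $v+Q$ for which $A(v,s,\sigma)$ occurs;
\item[3)] in the cube model, $\xi_s\cap W_L$ is $s^{-\beta-6}$-generic.
\end{itemize}
By \eqref{e:chain} and a Poisson tail bound, the probability that 1) fails decays faster than any power of $s$. Events $A(v,s,\sigma)$ belonging to different shells depend on disjoint regions, so 2) fails with probability at most $Cs^{d-\alpha l_0}$. By the Mecke formula, 3) fails with probability at most $Cs^4s^{-\beta-6}$. Hence $\PP[G_s^c]\le Cs^{-\beta-2}$. Let $T$ be the first $s\in\mathcal T$ for which $G_s$ occurs. Then $\{T=s\}\in\mathcal F_s$ and $\PP[T=2s]\le\PP[G_s^c]$, so $\E[T^{\beta+1}]<\infty$.

Work on the event $\{T=s\}$. By 1), the part $X$ of $X_s(\sigma)$ in $W_L$ depends on $\sigma$ only through the conflicts among the particles of $\xi_s$ in $W_{s^2}$. Each pair of particles supplies one threshold for each coordinate of $\sigma$. These thresholds cut $\Sigma$ into at most $(s^{4d+4})^d=s^\beta$ pieces on which $X$ is constant.

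By 2) and Lemma \ref{l:slow}(ii), for every $\sigma\in\Sigma$ some shell contains no particle of $V_s(\sigma)$. Particles outside $W_L$ conflict with nothing in any shell, so $\sigma\in S(X,r)$ for some $r$. Subdivide each piece according to the least such $r$. In the cube model the pieces are boxes and $S(X,r)$ is semialgebraic by the Tarski--Seidenberg theorem, so the resulting sets $S$ are semialgebraic.

For $\sigma\in S$, nothing is accepted in the shell after time $s$, and particles beyond the shell do not conflict with those in $W_r$. So given $\mathcal F_s$, the evolution in $W_r$ after time $s$ is the window process. On $\{T=s\}$ define $H_J(t):=\E[\int_JN_t(\sigma)\,d\sigma\mid\mathcal F_s]$, taking the version given by \eqref{e:H2} when $t>s$. Then \eqref{e:H} follows from \eqref{e:scale}.
\end{proof}

\section{Convergence in a window and a lower bound}

This section and the next concern the cube model. We first show that in a window, an upper bound of the right order already implies convergence.

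We use the following special case of a theorem of Comte, Lion and Rolin \cite{CLR}. If $Z\subset\R\times\R^k$ is semialgebraic and every fibre $Z_u\subset\R^k$ has finite volume $G(u)$, then $G$ is a polynomial in finitely many globally subanalytic functions and logarithms of positive such functions. A globally subanalytic function of one variable has a convergent Puiseux expansion at $+\infty$ \cite{vdD}. Thus for large $u$, $G(u)$ is a polynomial in $\log u$ whose coefficients are convergent Puiseux series. In particular,
\begin{equation}\label{e:CLR}
\text{either $G(u)=0$ for all large $u$, or}\quad G(u)\sim a\,u^{q}(\log u)^l
\end{equation}
for some $a>0$, rational $q$ and integer $l\ge0$.

We also need an explicit description of the window process. List $X$ as $x_1,\dots,x_n$, and let $x_{n+1},\dots,x_\kappa$ be the points accepted afterwards, so that $\kappa\le m$. Set $V_j:=V(\{x_1,\dots,x_j\},\sigma)\cap W_r$. On $\{\kappa\ge N\}$, the vector $(x_{n+1},\dots,x_N)$ has density
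\begin{equation}\label{e:dens}
\prod_{j=n+1}^N\frac{\ind\{x_j\in V_{j-1}\}}{\lambda_d(V_{j-1})}.
\end{equation}
Here and below, such a fraction is zero when its numerator is. The point $x_N$ is accepted at time $\sum_{j=n}^{N-1}E_j/\lambda_d(V_j)$, where the $E_j$ are standard exponential variables, independent of each other and of the points.

\begin{proposition}\label{p:conv}
Let $S\subset S(X,r)$ be semialgebraic and set $U(t):=\int_Su_{X,r,\sigma}(t)\,d\sigma$. If $U(t)=O(\psi(t))$, then $U(t)/\psi(t)$ converges as $t\to\infty$.
\end{proposition}

\begin{proof}
For $n<N\le m$, write $(E_n,\dots,E_{N-1})=\Gamma_N\,(w_n,\dots,w_{N-1})$, where $\Gamma_N$ is the sum of these variables. Then $\Gamma_N$ has a gamma law, and $w$ is independent of it and uniform on the simplex. So $U(t)=\sum_N\E[G_N(t/\Gamma_N)]$, where
\[
G_N(u):=\int_S\PP\Big[\kappa\ge N,\ x_N\in Q,\ \sum_{j=n}^{N-1}\frac{w_j}{\lambda_d(V_j)}>u\Big]\,d\sigma\le1 .
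\]
By inclusion--exclusion, $\lambda_d(V_j)$ is a semialgebraic function of $\sigma$ and the points. Hence by \eqref{e:dens}, $G_N(u)$ is the volume under the graph of a non-negative function that is semialgebraic jointly in $u$ and the variables of integration. Thus \eqref{e:CLR} applies to $G_N$.

Since $G_N$ is non-increasing, $G_N(t)\PP[\Gamma_N\ge1]\le U(t)=O(\psi(t))$. By \eqref{e:CLR}, $G_N/\psi$ therefore has a finite limit $a_N$. Also $G_N(u)$ is at most a constant times $(\log(2+u))^{d-1}/u$ for all $u>0$. So for $t\ge2$, the ratio $G_N(t/\Gamma_N)/\psi(t)$ is at most a constant times the integrable variable $\Gamma_N(1+|\log\Gamma_N|)^{d-1}$. This ratio tends to $a_N\Gamma_N$, and dominated convergence finishes the proof.
\end{proof}

The next result will show that $c_d>0$.

\begin{lemma}\label{l:low}
For $t\ge2$ we have $\Delta(t)\ge c\,\psi(t)$.
\end{lemma}

\begin{proof}
Take $\sigma=(1,\dots,1)$. Let $e_1,\dots,e_d$ be the standard basis and set
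\[
v_i:=e_i+\tfrac1{10}\Big(\sum_{j>i}e_j-\sum_{j<i}e_j\Big).
\]
For non-zero $k\in\{-1,0,1\}^d$, put $p_k:=\pm v_i$ if $k=\pm e_i$, and $p_k:=\frac65k$ otherwise. These points are at mutual $\ell^\infty$-distance at least $1.1$. (For $i<j$, look at coordinate $i$ of $v_i-v_j$ and coordinate $j$ of $v_i+v_j$.) With positive probability, $\xi_1\cap[-3,3]^d$ consists of exactly one point $x_k$ within $\ell^\infty$-distance $0.01$ of each $p_k$. Condition on this event. All the $x_k$ are accepted.

For $y\in[-\frac32,\frac32]^d$, define $k$ by $k^i=\mathrm{sgn}(y^i)\ind\{|y^i|\ge\frac12\}$. If $k\ne0$, then $y$ conflicts with $x_k$. If $k=0$, then $y$ is vacant at time $1$ exactly when it lies in
\[
B:=\prod_{i=1}^d\big(x_{-e_i}^i+1,\ x_{e_i}^i-1\big)\subset[-0.01,0.01]^d .
\]
So if $B\neq\varnothing$, the first arrival in $B$ is accepted. It comes after time $t$ with probability at least $e^{-t\lambda_d(B)}$. The variables $x^i_{e_i}-x^i_{-e_i}-2$ are independent, with densities bounded below on $(0,0.01)$. Now use \eqref{e:int}.
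\end{proof}

\section{Proof of Theorem \ref{t:main}}

The remaining ingredient is the following bound, which we prove after deducing the theorem from it. It matters that the dependence on $\zeta$ is only logarithmic.

\begin{proposition}\label{p:key}
If $X$ is $\zeta$-generic with $0<\zeta\le1/2$, then for all $t\ge2$,
\[
\int_{S(X,r)}u_{X,r,\sigma}(t)\,d\sigma\le C(\log(1/\zeta))^{d(m+1)}\,\psi(t).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\eps\in(0,1)$ and apply Proposition \ref{p:red} with $J=[1,1+\eps]^d$. For $t\ge2T$ we have $\psi(t-T)\le2\psi(t)$, so \eqref{e:H2} and Proposition \ref{p:key} give
\[
H_J(t)/\psi(t)\le CT^\beta(\log T)^{d(m+1)}\le CT^{\beta+1}.
\]
For $2\le t<2T$ the last bound holds because $H_J\le m$. Proposition \ref{p:conv}, applied to each term of \eqref{e:H2}, shows that $H_J(t)/\psi(t)$ converges almost surely. By dominated convergence, $\eps^{-d}\E H_J(t)/\psi(t)$ has a finite limit $a_\eps$.

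Put $\theta:=(1+\eps)^d$. Since $\Delta$ is non-increasing, \eqref{e:H} gives
\[
\theta^{-1}\Delta(\theta t)\le\eps^{-d}\,\E H_J(t)\le\Delta(t).
\]
As $\psi(\theta t)\sim\psi(t)/\theta$, it follows that
\[
\limsup_{t\to\infty}\frac{\Delta(t)}{\psi(t)}\le\theta^2a_\eps\le\theta^2\liminf_{t\to\infty}\frac{\Delta(t)}{\psi(t)}.
\]
Letting $\eps\downarrow0$ shows that $\Delta/\psi$ has a finite limit. It is positive by Lemma \ref{l:low}.
\end{proof}

To prove Proposition \ref{p:key} we study one coordinate at a time. Let $n\le N\le m$, and fix \emph{initial values} $y_1,\dots,y_n\in[-L,L]$. A \emph{pair} is an ordered pair $p=(a,b)$ of distinct indices in $\{1,\dots,N\}$, and $\max p$ is the larger of them. Its \emph{gap} is
\[
g_p:=y_b-y_a-2s,
\]
where $s\in[1,2]$ stands for one coordinate of $\sigma$. A \emph{scheme} assigns to each $j\in\{n+1,\dots,N\}$ a pair $p_j=(a_j,b_j)$ with $\max p_j<j$. It defines the measure
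\begin{equation}\label{e:mu}
d\mu:=\ind\{1\le s\le2\}\,ds\prod_{j=n+1}^N\frac{\ind\{y_{a_j}+s<y_j<y_{b_j}-s\}}{g_{p_j}}\,dy_j .
\end{equation}
Thus $y_j$ is uniform in an interval of length $g_{p_j}$, and mass is lost if this interval is empty. The measure $\mu$ has mass at most $1$, and under it all the $y_j$ lie in $[-L,L]$. Integrating out $y_N$ leaves at most the measure of the shortened scheme.

We want each gap to have a bounded density at zero. Our first bound misses this by logarithms, but it holds for all initial values.

\begin{lemma}\label{l:one}
For all initial values, schemes and pairs $p$, and all $0<h\le1/2$,
\[
\mu[|g_p|\le h]\le Ch(\log(1/h))^m .
\]
\end{lemma}

\begin{proof}
We prove the bound with exponent $N-n$ in place of $m$, by induction on $N$. If $N=n$, then $s$ is confined to an interval of length $h$.

Let $N>n$, and let $\mu'$ be the measure of the shortened scheme. If $\max p<N$, integrate out $y_N$ and use the inductive hypothesis. Otherwise, integration over $y_N$ gives at most $\min(1,2h/g_{p_N})\ind\{g_{p_N}>0\}$. Splitting the range of $g_{p_N}$ dyadically, we obtain
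\[
\mu[|g_p|\le h]\le\mu'[|g_{p_N}|\le h]+4h+\sum_{k\ge1:\,2^{-k}>h}2^{k+2}h\,\mu'[|g_{p_N}|\le2^{-k}].
\]
The sum has at most $\log_2(1/h)$ terms, and the inductive hypothesis applies to $\mu'$.
\end{proof}

The next lemma is the slab estimate. A point placed in a narrow gap lies almost midway between the two points that bound the gap, so it cannot create another narrow gap with either of them. A second narrow gap therefore needs a further coincidence, and this coincidence does not involve $s$.

\begin{lemma}\label{l:two}
Let $\delta:=(2m)^{-m^2}$. Suppose the initial values are $\zeta$-generic, with $0<6h^\delta<\zeta\le1/2$. Then for distinct pairs $p,p'$,
\[
\mu[|g_p|\le h,\ |g_{p'}|\le h]\le Ch^{1+\delta/4}.
\]
\end{lemma}

\begin{proof}
Set $\eps_k:=h^{(2m)^{-k}}$, so that $h=\eps_0<\dots<\eps_{m^2}=h^\delta$. Consider an outcome in the event in question at which the density of $\mu$ is positive. There are fewer than $m^2$ pairs, so we can choose $k<m^2$ such that no pair $q$ has $\eps_k<|g_q|\le\eps_{k+1}$. Call $q$ \emph{tight} if $|g_q|\le\eps_k$. Call an index $j>n$ \emph{pinned} if $p_j$ is tight, and call all other indices \emph{free}.

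There are at least two tight pairs, namely $p$ and $p'$. Order the tight pairs $q$ by $\max q$, breaking ties arbitrarily, and let $q_1=(a,b)$ and $q_2=(a',b')$ be the first two. If $j\le\max q_2$ is pinned, then $p_j$ is tight and $\max p_j<\max q_2$. Hence $p_j=q_1$, and in particular $j>\max q_1$. Thus $a$ and $b$ are free. Moreover, if $j\in\{a',b'\}$ is pinned, then $y_j$ is within $\eps_k/2$ of $(y_a+y_b)/2$.

For $j\in\{a',b'\}$, put $\tilde y_j:=y_j$ if $j$ is free, and $\tilde y_j:=(y_a+y_b)/2$ if it is pinned. Since $|g_{q_2}-g_{q_1}|\le2\eps_k$,
\begin{equation}\label{e:slab}
|\Lambda|\le6\eps_k,\qquad\text{where}\quad\Lambda:=2(\tilde y_{b'}-\tilde y_{a'}-y_b+y_a).
\end{equation}
Here $\Lambda$ is a linear form in at most four free variables, with integer coefficients of modulus at most $4$. It is not the zero form. Indeed, otherwise $\tilde y_{b'}-\tilde y_{a'}$ would have coefficient $1$ at $y_b$ and $-1$ at $y_a$, forcing $q_2=q_1$. Since $6\eps_k<\zeta$, genericity shows that $\Lambda$ has a non-zero coefficient at some free index greater than $n$.

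Now fix $k$, the set $F$ of free indices greater than $n$, and the form $\Lambda$; there are at most $C$ choices. On the corresponding event, the factor in \eqref{e:mu} indexed by $j\in F$ is at most $\eps_{k+1}^{-1}\ind\{|y_j|\le L\}$. Replace these factors by this bound, and fix $(y_j)_{j\in F}$. After relabelling, the remaining factors form a measure of type \eqref{e:mu} in which all the free variables are initial values. By Lemma \ref{l:one}, it gives $\{|g_p|\le h\}$ mass at most $Ch(\log(1/h))^m$.

The set of $(y_j)_{j\in F}\in[-L,L]^F$ satisfying \eqref{e:slab} has volume at most $C\eps_k$. So the contribution of our choice is at most
\[
C\,\eps_k\,\eps_{k+1}^{-m}\,h(\log(1/h))^m=C\,\eps_k^{1/2}\,h(\log(1/h))^m\le Ch^{1+\delta/4}.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:sharp}
If the initial values are $\zeta$-generic with $0<\zeta\le1/2$, then for all pairs $p$ and all $h>0$,
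\[
\mu[|g_p|\le h]\le C(\log(1/\zeta))^{m+1}h .
\]
\end{lemma}

\begin{proof}
If $\max p\le n$, the left side is at most $h$. Otherwise we may shorten the scheme so that $\max p=N$; then $p\ne p_N$. Given the other variables, $y_N$ is uniform on an interval of length $\ell:=g_{p_N}$. If $|g_p|\le h$ somewhere on this interval, then $|g_p|\le h+\ell$ on all of it. Hence
\[
\mu[|g_p|\le h]\le\int\frac{2h}{\max(h,\ell)}\,\ind\{|g_p|\le h+\ell\}\,d\mu .
\]
Split according to whether $\max(h,\ell)$ exceeds $1/4$ or lies in $(2^{-k-2},2^{-k-1}]$ with $k\ge1$. The right side is then at most
\[
8h+8h\sum_{k\ge1}2^k\mu\big[|g_p|\le2^{-k},\ |g_{p_N}|\le2^{-k}\big].
\]
If $6\cdot2^{-k\delta}<\zeta$, the $k$th term of the sum is at most $C2^{-k\delta/4}$ by Lemma \ref{l:two}. The other terms have $k\le C\log(1/\zeta)$, and each is at most $Ck^m$ by Lemma \ref{l:one}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:key}]
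At most one point is accepted in $Q$. If any point is accepted after time $t$, then one of the waiting times exceeds $t/m$. Therefore
\begin{equation}\label{e:wait}
u_{X,r,\sigma}(t)\le\sum_{N=n}^{m-1}\E\big[\ind\{\kappa>N\}\exp(-t\lambda_d(V_N)/m)\big].
\end{equation}
For a pair $p=(a,b)$, write $I^i_p:=(x_a^i+\sigma_i,\,x_b^i-\sigma_i)$ and $g_p^i:=x_b^i-x_a^i-2\sigma_i$. Let $\sigma\in S(X,r)$ and apply Lemma \ref{l:box} with $U=W_{r+2}$. A vacant box meeting $W_r$ cannot enter the shell. So $V_j$ is a union of boxes $I^1_{q_1}\times\dots\times I^d_{q_d}$ with all $\max q_i\le j$. Each of these has volume at most $\lambda_d(V_j)$, and so
\begin{align}
\frac{\ind\{x\in V_j\}}{\lambda_d(V_j)}&\le\sum_{q_1,\dots,q_d}\ \prod_{i=1}^d\frac{\ind\{x^i\in I^i_{q_i}\}}{g^i_{q_i}},\label{e:dom}\\
\ind\{V_j\ne\varnothing\}\,e^{-t\lambda_d(V_j)/m}&\le\sum_{q_1,\dots,q_d}\ind\Big\{\min_ig^i_{q_i}>0\Big\}\exp\Big(-\frac tm\prod_{i=1}^dg^i_{q_i}\Big),\label{e:dom2}
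\end{align}
where the sums run over \emph{all} pairs with $\max q_i\le j$.

Insert \eqref{e:dom} into each factor of \eqref{e:dens}, use \eqref{e:dom2} with $j=N$, and then enlarge the range of $\sigma$ to $[1,2]^d$. In each resulting term, the measure on the variables $(\sigma_i,x_{n+1}^i,\dots,x_N^i)_{i\le d}$ is a product over $i$ of measures of type \eqref{e:mu}, with $\zeta$-generic initial values. Thus the integral of \eqref{e:wait} over $S(X,r)$ is bounded by a sum of at most $C$ terms
\[
\int\exp(-th_1\cdots h_d/m)\,\nu_1(dh_1)\cdots\nu_d(dh_d),
\]
where $\nu_i$ is the distribution of a gap under such a measure, restricted to $(0,\infty)$.

Each $\nu_i$ is carried by $(0,2L]$. By Lemma \ref{l:sharp}, $\nu_i((0,h])\le\Theta h$ for all $h>0$, where $\Theta:=C(\log(1/\zeta))^{m+1}$. The integrand is non-negative and decreasing in each variable, so we may replace each $\nu_i$ in turn by $\Theta$ times Lebesgue measure on $(0,2L]$. By \eqref{e:int}, the result is at most $C\Theta^d\psi(t)$.
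\end{proof}

\section{Proof of Theorem \ref{t:rot}}\label{s:rot}

We turn to the rotated model. For $z=(x,g)$ and $z'=(x',g')$, let $\varphi(z,z')$ be the least $\sigma\ge0$ at which they conflict. This is the gauge of the convex body $gK-g'K$, evaluated at $x'-x$. That body lies in $B(0,1)$ and contains a fixed ball about the origin. Hence $\varphi(z,z')\ge\|x-x'\|$, and $\min(\varphi,3)$ is Lipschitz. Set
\[
D_X(z):=\min\Big(3,\ \min_{z'\in X}\varphi(z,z')\Big),\qquad\text{so that}\quad V(X,\sigma)=\{D_X>\sigma\}.
\]
There is thus a constant $c_1\in(0,1)$ such that
\begin{equation}\label{e:ball}
D_X(z)>\sigma+h\quad\Longrightarrow\quad V(X,\sigma)\text{ contains the ball of radius $c_1h$ about $z$}.
\end{equation}
Balls of radius $h\le1$ in $\R^d\times M$ have measure between $ch^f$ and $Ch^f$.

\begin{proof}[Proof of Lemma \ref{l:slow} for the rotated model]
Again take $v=0$. Let $k_0$ bound the size of a conflict-free family in $[-3,4]^d$ for $\sigma\ge1$. Set $\gamma:=1/(4fk_0)$, $s_j:=T^{\gamma^j}$ and $\eta_j:=s_j^{-1/(2f)}$, and let $F(X):=\sup_{Q\times M}D_X$. For $\sigma\in[1,2]$, let $A(0,T,\sigma)$ be the event that for some $j\in\{0,\dots,k_0\}$, one of the following holds:
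\begin{itemize}
\item[(a)] some ball of radius $c_1\eta_j$ about a point of $Q\times M$ misses $\xi_{s_j}$;
\item[(b)] $|F(X)-\sigma|\le2\eta_j$ for some family $X\subset\xi_{s_{j+1}}$ of at most $k_0$ particles in $[-3,4]^d$.
\end{itemize}
Suppose $V_T(\sigma')$ has a particle in $Q$, with $|\sigma'-\sigma|\le1/T$. Choose $j\le k_0$ such that, with parameter $\sigma'$, nothing is accepted in $[-3,4]^d$ during $(s_{j+1},s_j]$. Let $X$ be the part of $X_{s_j}(\sigma')$ in $[-3,4]^d$. Then $D_X=D_{X_{s_j}(\sigma')}$ on $Q\times M$, and $F(X)>\sigma'$. If $F(X)>\sigma'+\eta_j$, then (a) holds by \eqref{e:ball} and \eqref{e:empty}. Otherwise (b) holds. This proves part (ii) of the lemma.

By a covering argument, (a) has probability at most $C\eta_j^{-f}\exp(-cs_j^{1/2})$. The probability of (b), integrated over $\sigma\in[1,2]$, is at most $C\eta_js_{j+1}^{k_0}=Cs_j^{-1/(4f)}$. So with $\alpha:=\gamma^{k_0}/(8f)$, the function $\sigma\mapsto\sum_{T\in\mathcal T}T^\alpha\PP[A(0,T,\sigma)]$ is integrable. Take $\Sigma$ to be a compact set of positive measure on which it is bounded.
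\end{proof}

In a window, the main point is that varying $\sigma$ produces few different packings, because each accepted particle must set a record.

\begin{lemma}\label{l:rec}
For all $X$ and $r$, and all $t\ge2$,
\[
\int_{S(X,r)}u_{X,r,\sigma}(t)\,d\sigma\le Ct^{-1/f}(\log t)^{m+1}.
\]
\end{lemma}

\begin{proof}
We may assume that $t$ is large. Let $z_1,\dots,z_N$ be the particles offered to the window process by time $t$, in order. Given the Poisson variable $N$, they are independent and identically distributed. Let $\mathcal X$ be the collection of packings present at time $t$, as $\sigma$ ranges over $S(X,r)$.

Suppose that for some $\sigma$ the accepted indices are $i_1<\dots<i_k$. Put $i_0:=0$ and $Y_l:=X\cup\{z_{i_1},\dots,z_{i_{l-1}}\}$. Then for each $l\le k$,
\[
D_{Y_l}(z_{i_l})>D_{Y_l}(z_i)\qquad\text{whenever }i_{l-1}<i<i_l .
\]
This condition does not involve $\sigma$. By symmetry, its probability given $N$ and $z_1,\dots,z_{i_{l-1}}$ is at most $1/(i_l-i_{l-1})$. Summing over index sequences gives
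\[
\E[\#\mathcal X]\le\sum_{k=0}^m\E\big[(1+\log(N+1))^k\big]\le C(\log t)^m .
\]

Put $h:=t^{-1/f}\log t$. Since $f\ge2$, outside an event of probability at most $C/t$ every ball of radius $c_1h$ contained in $W_r\times M$ receives a particle by time $t$. Assume this is so. Suppose $\sigma$ yields $Y\in\mathcal X$ and the window is not jammed at time $t$. Then $R(Y):=\sup_{W_r\times M}D_Y$ exceeds $\sigma$. Also $R(Y)\le\sigma+h$, since otherwise \eqref{e:ball} gives a vacant ball of radius $c_1h$, which cannot enter the shell and has received no particle. So the set of such $\sigma$ has measure at most $h\,\#\mathcal X$. At most $m$ particles are ever accepted, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rot}(i)]
Apply Proposition \ref{p:red} with $J=\Sigma$. Use Lemma \ref{l:rec} when $t\ge2T$, and $H_\Sigma\le m$ otherwise. This gives $H_\Sigma(t)\le CT^{\beta}t^{-1/f}(\log t)^{m+1}$ for $t\ge2$. By \eqref{e:H} and monotonicity, $\Delta(2^dt)\le C\,\E H_\Sigma(t)$, and the result follows.
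\end{proof}

For the lower bound we construct a cage that just holds one particle. Let $d=2$ and $f=3$. Let $z_0$ be the particle $K$ itself, and use centre and angle as coordinates near $z_0$. Particles are viewed as sets at size $\sigma=1$, and families as ordered tuples.

\begin{lemma}\label{l:cage}
Suppose a finite family $X^0$ has the following properties.
\begin{itemize}
\item[(a)] The only particle that meets $K$ and has no interior point in common with any member of $X^0$ is $K$.
\item[(b)] Near $(z_0,X^0)$ there are $C^1$ functions $\chi_1,\dots,\chi_4$ with $D_X(z)\le\min_k\chi_k(z,X)$. At $(z_0,X^0)$ they all equal $1$, and the origin of $\R^3$ is interior to the convex hull of their $z$-gradients.
\item[(c)] Arbitrarily close to $X^0$ there is a family $X^1$ of pairwise disjoint particles such that $\chi_k(z_0,X^1)=1$ for all $k$, and $D_X(z)=\min_k\chi_k(z,X)$ near $(z_0,X^1)$.
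\end{itemize}
Then $\liminf_{t\to\infty}t^{1/3}\Delta(t)>0$.
\end{lemma}

\begin{proof}
The four gradients are affinely independent. So by the implicit function theorem, for $X$ near $X^0$ the equations $\chi_k(z,X)=R$, $1\le k\le4$, have a unique solution $(z_X,R_X)$ near $(z_0,1)$, and it is continuous in $X$. By (b), there is a fixed open ball $U$ about $z_0$ such that for $X$ near $X^0$,
\[
D_X(z)\le R_X-c\|z-z_X\|,\qquad z\in U.
\]
Take $\sigma=R_X-h$, and let $V^*$ be the set of particles of $V(X,\sigma)$ that conflict with $z_X$. By (a) and compactness, there is $h_0>0$ such that $V^*\subset U$ for all $h\in(0,h_0)$ and all $X$ near $X^0$. Then $V^*$ has measure at most $Ch^3$.

Choose $X^1$ as in (c), close enough to $X^0$ for all this to apply near $X^1$. Then $(z_{X^1},R_{X^1})=(z_0,1)$. So for all $X$ in a small open neighbourhood $O$ of $X^1$, we have $D_X(z_X)=R_X$, and $X$ is conflict-free at size $R_X$. We may assume that $\frac12<R_X-h_0<R_X<2$.

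With positive probability, the particles offered in a fixed large box up to time $1$ form a family $X\in O$. For $\sigma=R_X-h$ they are all accepted, and $z_X$ stays vacant unless a particle arrives in $V^*$. The vacant set is open. So if $z_X$ is vacant at time $t$, then almost surely a particle is accepted within distance $3$ of it after time $t$. The scaling identity \eqref{e:scale} holds for all $\sigma>0$, and therefore
\[
C\Delta(t/4)\ge\int_{1/2}^2\sigma^{-2}\Delta(\sigma^2t)\,d\sigma\ge c\int_0^{h_0}e^{-Cth^3}\,dh\ge ct^{-1/3}
\]
for $t\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rot}(ii)]
We verify the conditions of Lemma \ref{l:cage}. Each $\chi_k$ will be the size at which a given contact closes. Suppose this contact is at $p\in\partial K$, with unit normal $\nu$ pointing out of $K$. Moving $K$ with velocity $v$ and angular velocity $\omega$ closes it at rate $\langle v,\nu\rangle+\omega(p^1\nu^2-p^2\nu^1)$, while increasing $\sigma$ closes it at a positive rate. So the $z$-gradient of $\chi_k$ is a negative multiple of
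\begin{equation}\label{e:grad}
(\nu^1,\ \nu^2,\ p^1\nu^2-p^2\nu^1).
\end{equation}
Below, $A=\mathrm{diag}(a_1,a_2)$ with $a_1,a_2>0$. All lattices are truncated at a large fixed radius, beyond which their translates of $K$ cannot touch a particle that meets $K$.

\medskip\noindent\emph{Ellipses.} Let $K=A\mathbb D$, where $\mathbb D$ is the unit disc and $a_1\ne a_2$. Let $\mathcal L$ be the lattice generated by $(2,0)$ and $(1,\sqrt3)$. Let $X^0$ consist of the translates $K+Av$ with $v\in\mathcal L\setminus\{0\}$.

Take the $\chi_k$ to be $\varphi(z,z')$, for the four neighbours $z'$ corresponding to $v=(\pm1,\pm\sqrt3)$. These functions are $C^1$, because ellipses have smooth boundaries of positive curvature. For $v=2(\cos\theta,\sin\theta)$, the vector \eqref{e:grad} is a positive multiple of
\[
\big(a_1^{-1}\cos\theta,\ a_2^{-1}\sin\theta,\ (a_1/a_2-a_2/a_1)\cos\theta\sin\theta\big).
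\]
These four vectors span $\R^3$ and sum to zero, so (b) holds.

For (c), replace the four vectors $v$ by $2(\pm\cos\theta,\pm\sin\theta)$ with $\theta=\pi/3-\eps^2$, and multiply every other $v$ by $1+\eps$. Then only the four chosen neighbours touch $K$. They are disjoint from each other, and so are the dilated translates. If $w$ is one of the four original vectors and $v$ is another vector with $\|v-w\|=2$, then
\[
\|(1+\eps)v-w\|^2=4+\eps\|v\|^2+O(\eps^2).
\]
Hence all the translates are disjoint for small $\eps>0$.

For (a), apply $A^{-1}$. We must show that an ellipse $\mathcal E$ of area $\pi$, whose interior misses the unit discs centred on $\mathcal L\setminus\{0\}$, equals $\mathbb D$. Write $\mathcal E=y+P\mathbb D$, where $P$ is symmetric with eigenvalues $b\ge1$ and $1/b$. Each component of the complement of the discs has diameter at most $2\sqrt3$, so $b\le\sqrt3$. Since $\mathcal E+\mathbb D\supset y+(P+I)\mathbb D$, the lattice $\mathcal L':=(P+I)^{-1}\mathcal L$ has at most one point in the open unit disc centred at $y':=(P+I)^{-1}y$.

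Suppose $b>1$. Then $\det(P+I)>4$, so $\mathcal L'$ has covolume less than $\sqrt3/2$. The minimal length $\ell$ in a planar lattice satisfies $\ell^2\le(2/\sqrt3)\times\text{covolume}$, so here $\ell<1$. Also $\ell\ge2/(1+\sqrt3)>1/2$. The lattice $\mathcal L'$ lies on parallel lines less than $\sqrt3/(2\ell)$ apart, with spacing $\ell$ along each line.

No such line is at distance less than $\sqrt{1-\ell^2}$ from $y'$, since its chord would be longer than $2\ell$ and would contain two lattice points. So the two lines adjacent to $y'$ are both at distance less than
\[
\frac{\sqrt3}{2\ell}-\sqrt{1-\ell^2}\le\frac{\sqrt3}2
\]
from it. (This inequality is equivalent to $3(1-\ell)\le4\ell^2(1+\ell)$, which holds for $\ell\ge1/2$.) Both chords are then longer than $1$, so each contains a lattice point, a contradiction.

Thus $b=1$, and $y$ is at distance at least $2$ from $\mathcal L\setminus\{0\}$. The covering radius of $\mathcal L$ is $2/\sqrt3$, so $\|y\|\le2/\sqrt3$. If $y\ne0$, a shortest vector $v\in\mathcal L$ within angle $\pi/6$ of $y$ has $\|y-v\|<2$. So $y=0$, as required.

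\medskip\noindent\emph{Rectangles.} Let $K=A[-\frac12,\frac12]^2$. For a small $\eps>0$, let $X^0$ consist of the translates $K+Av$, where $v$ is $\pm(1,\eps)$, or $\pm(-\eps,1)$, or $(1+2\eps)k$ with $k\in\Z^2$ and $\|k\|_1\ge2$. These are pairwise disjoint.

As $\eps\to0$ they tend to a tiling with the tile $K$ removed. So by compactness, for small $\eps$ any particle as in (a) is obtained from $K$ by a small translation and a rotation through a small angle $\omega$. It cuts the horizontal axis in a segment of length $a_1/\cos\omega$, which must fit between the two neighbours $K\pm A(1,\eps)$. Hence $\omega=0$ and there is no horizontal shift. The vertical axis shows in the same way that there is no vertical shift. This gives (a), and we now fix $\eps$.

The points $\pm A(\frac12,\eps-\frac12)$ are corners of neighbours, lying in the relative interior of sides of $K$. The points $\pm A(-\frac12,\frac12)$ are corners of $K$, lying in the relative interior of sides of neighbours. Let $\chi_k(z,X)$ be the size near $1$ at which the $k$th of these corners lies on its side. Then $\chi_k$ is smooth and $D_X\le\chi_k$. The vectors \eqref{e:grad} are $(\pm1,0,a_2(\frac12-\eps))$ and $(0,\pm1,-a_1/2)$, so (b) holds.

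Each of the four points is an endpoint of the segment shared by $K$ and the neighbour concerned. Rotate that neighbour slightly about the point, in the direction that opens the segment. It then touches $K$ only at this point, and the line of the side separates the two bodies. The same is true for nearby $(z,X)$ at size $\chi_k$, so there $\varphi=\chi_k$ for this neighbour. No other member of the family touches $K$, and (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rot}(iii)]
Let $K$ be the convex hull of $B(0,a)$ and the point $1.005\,ae_1$, with $a=1/4$. Then $f=3$, and the tip $K\setminus B(0,a)$ lies within distance $0.1a$ of $ae_1$. We show that the tip can always be turned out of the way.

Let $Y$ be conflict-free at size $\sigma$. Suppose $D_Y(z)>\sigma+h$, where $z$ has centre $x$ and $h\le0.02$, and put $b:=\sigma a$. Then $B(x,b+ha)$ misses the particles of $Y$ at size $\sigma$. The point $x$ and the centres of $Y$ are more than $2b$ apart from each other. No point is at distance less than $2b/\sqrt3$ from three of them, because two of the three would subtend an angle of at most $2\pi/3$ there.

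So the open discs of radius $2b/\sqrt3$ about the centres of $Y$ cut the circle $\partial B(x,b)$ in disjoint proper open arcs. By connectedness they miss a point $p$ of the circle. This point is at distance at least $(2/\sqrt3-1.005)b>0.14b$ from every particle of $Y$. It follows that $V(Y,\sigma)$ contains every $(x',g')$ with
\[
\|x'-x\|<ha\qquad\text{and}\qquad\|g'e_1-(p-x)/b\|<0.02 .
\]

Such a product of a disc and an arc has measure at least $ch^2$. Take $h=t^{-1/2}\log t$. Outside an event of probability at most $C/t$, every such product contained in $W_r\times M$ receives a particle by time $t$. Using these sets in place of the balls of \eqref{e:ball}, the proof of Lemma \ref{l:rec} gives the bound $Ct^{-1/2}(\log t)^{m+1}$. The proof of part (i) then gives the same bound for $\Delta(t)$.
\end{proof}

\end{document}
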